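\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\swapnumbers
\newtheorem{thm}{Theorem}[section]
\newtheorem*{nnthm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\mc}{\mathcal}
\renewcommand{\O}{\mathcal O}
\renewcommand{\P}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\G}{\mathbb G}
\newcommand{\Fib}{\mathcal F\mathit{ib}}
\newcommand{\Iso}{\mathcal I\mathit{so}}
\newcommand{\fBr}{\widehat{\mathrm{Br}}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Con}{Con}

\title[Projective liftings of elliptic surfaces]{Projective liftings of elliptic surfaces in characteristic at least five}
\author{Claude}
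\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every relatively minimal elliptic surface in characteristic $p\ge5$ lifts to characteristic zero, together with its fibration and any given ample line bundle. Combined with Partsch's counterexamples in characteristic two and three, this settles the question of Katsura and Ueno for every $p$. It follows that for $p\ge 5$ a surface without a projective lifting is of general type. The main step is a bound for the number of moduli of elliptic surfaces whose Brauer group has positive dimension.
\end{abstract}

\maketitle

\section{Introduction}

Katsura and Ueno \cite{KU} raised the question whether elliptic surfaces of Kodaira dimension one in characteristic $p$ always come from characteristic zero. Partsch \cite{Pa} showed that the answer is no for $p=2,3$. His examples use the large automorphism groups of supersingular elliptic curves, which exist only for these primes. He also showed that the question is deep for the other primes: lifting the surfaces $(E\times C)/G$, with $G$ a cyclic group of translations, is equivalent to Oort's conjecture on cyclic covers. That conjecture has since been proved by Obus--Wewers \cite{OW} and Pop \cite{Po}. Here we treat all elliptic surfaces.

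\begin{nnthm}[\ref{main}]
Let $k$ be an algebraically closed field of characteristic $p\ge5$, let $f\colon X\to C$ be a relatively minimal elliptic surface over $k$, and let $H$ be an ample line bundle on $X$. Then $(f,H)$ lifts to a smooth projective family over a finite extension of the ring of Witt vectors $W(k)$.
\end{nnthm}

There is no condition on the singular or wild fibres, on the $j$-map, or on the degree of $H$. Consequently every surface of Kodaira dimension at most one has a projective lifting if $p\ge5$ (Corollary \ref{surfaces}). The proof does not use \cite{OW} or \cite{Po}.

As in the work of Norman--Oort \cite{NO} on abelian varieties and of Deligne \cite{De} on K3 surfaces, we show that the deformation space is larger than its part in characteristic $p$. There are two difficulties.

The first is local. Multiple fibres contribute obstruction spaces which are too large, so the usual lower bound for the dimension is of no use. To each multiple fibre we attach a subscheme, its \emph{core}, which lifts to every deformation of the surface, fibred or not (Proposition \ref{core}). This makes just enough obstructions vanish. The construction rests on Raynaud's analysis of multiple fibres, as presented by Bertapelle and Tong \cite{BT}. The core is an analogue of the divisor of periodic points in Lubin's proof of Sen's theorem \cite{Lu}.

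The second difficulty is global, and it is what separates projective liftings from formal ones. The Tate--\v Safarevi\v c group of a Jacobian elliptic surface $J$ can have positive dimension $d(J)$, so torsors can have moduli which do not exist in characteristic zero. We have to show that these moduli are paid for by conditions on $J$. Write $g$ for the genus of the base and $\chi=\chi(\O_J)$.

\begin{nnthm}[\ref{brauer}]
A family of non-isotrivial Jacobian elliptic surfaces with $d(J)=d$ has at most $2g-2+10\chi-d$ moduli.
\end{nnthm}

Here $2g-2+10\chi$ is the number of moduli in characteristic zero. We also prove an isotrivial counterpart. The number $d(J)$ was studied by Ulmer \cite{Ul}. Lai, Longhi, Suzuki, Tan and Trihan \cite{LL} identified it with a $\mu$-invariant and proved that it vanishes generically if $\chi$ is large. Our bound is an analogue of the theorem of Faber and van der Geer \cite{FG} on the $p$-rank strata of curves.

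We combine two estimates. For families of large codimension we find a degeneration in which the moduli concentrate over one ordinary $j$-invariant. This uses an idea of Looijenga \cite{Lo} and a theorem of Keel \cite{Ke}. For families of small codimension we use an isotropy argument modelled on Ogus' work on K3 surfaces \cite{Og}, together with a formula for the Kodaira--Spencer map which over $\mathbb C$ is due to Shepherd-Barron \cite{SB}.

\section{Preliminaries}

\subsection{Notations}
Throughout, $k$ is algebraically closed of characteristic $p\ge5$, and $W=W(k)$. An \emph{elliptic surface} is a morphism $f\colon X\to C$ from a smooth projective surface to a smooth projective curve, whose geometric generic fibre is a smooth connected curve of genus one. We always assume it relatively minimal. We write $g$ for the genus of $C$ and $\chi=\chi(\O_X)$. The Jacobian surface $J\to C$ has minimal Weierstra\ss{} data $(L,a_4,a_6)$, with $a_i\in H^0(C,L^i)$ and $\deg L=\chi$, and a $j$-map $j\colon C\to\P^1$.

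We call $X$ \emph{isotrivial} if $j$ is constant. In this case put $\delta=6$ if $j=0$, $\delta=4$ if $j=1728$, and $\delta=2$ otherwise. Then $(a_4,a_6)$ equals $(0,h)$, $(h,0)$ or $(\alpha h^2,\beta h^3)$ respectively, where $\alpha,\beta\in k^\times$ and $h\in H^0(C,L^\delta)$ has zeros of order less than $\delta$. The expected number of moduli of $J$ is
\[
\tau=\begin{cases}2g-2+10\chi&\text{if $X$ is not isotrivial,}\\ 3g-3+\delta\chi&\text{if $X$ is isotrivial (and $j$ is kept fixed).}\end{cases}
\]

Deformations are taken over local Artinian $W$-algebras with residue field $k$. If a deformation problem $\mc D$ has hull $R$, and its infinitesimal automorphisms form a space of dimension $t^0$, we put
\[ \dim\mc D=\dim R-t^0 .\]
If $\mc D$ comes from a point of an algebraic stack over $W$, then $\dim R/pR-t^0$ is the dimension of the special fibre of the stack at that point.

\begin{lemma}\label{weier}
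Let $\mc X\to\mc C$ be a family of elliptic surfaces over a normal variety, or a formal family over a complete normal local domain with residue field $k$. Put $\lambda=\det Rf_*\O_{\mc X}$. Then the invariants $a_4,a_6$ of the smooth fibres extend to sections of $\lambda^4,\lambda^6$ on $\mc C$, and these give the minimal Weierstra\ss{} data of each member.
\end{lemma}
\begin{proof}
For a regular model over a discrete valuation ring with algebraically closed residue field, the kernel and the cokernel of $R^1f_*\O_X\to L^{-1}$ have the same length \cite[Theorem 3.1]{LLR}. So the generic isomorphism $\lambda\simeq L$ extends. This is the statement over a field. In a family it suffices, by normality, to extend over the points of codimension one with singular fibre. These lie over the generic point of the base, where the first case applies.

For a formal family over $B$ we argue in the same way over each complete local ring $B[[t]]$ of $\mc C$, where the relative curve is algebraizable. A prime $\mathfrak p$ of height one with singular fibre has $B[[t]]/\mathfrak p$ finite over $B$, so $\mathfrak p\cap B=0$. Taylor expansion at the image $t_0$ of $t$ gives a regular minimal model over $\overline{\mathrm{Frac}(B)}[[t-t_0]]$, and again the first case applies.
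\end{proof}

\subsection{Brauer groups}
Let $J$ be a Jacobian elliptic surface. Its formal Brauer group $\fBr(J)$ is a formal Lie group of dimension $p_g(J)$. We write $d(J)$ for the dimension of its unipotent part, that is, of the kernel of a large power of $p$. We use three standard facts.

\begin{enumerate}
\item[(B1)] We have $d(J)=p_g-\sum(1-\lambda)$, the sum running over the slopes $\lambda<1$ of $H^2_{\mathrm{cris}}(J)$ \cite{AM}. So in an irreducible family $d$ takes its generic value on a dense open set.
\item[(B2)] The flat cohomology $H^2(J,\mu_n)$ is the group of points of an algebraic group of dimension at most $d(J)$, and $H^2(J,\mu_p)$ is infinite if $d(J)>0$ (\cite{BO}, \cite[\S3.2]{GSY}). Over a finite field, the Brauer group of $J$ is the Tate--\v Safarevi\v c group of its generic fibre. Hence if $J$ is defined over a finite field, the $n$-torsion of the latter group over $\F_q(C)$ has order $O(q^{d(J)})$ as $q$ grows.
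\item[(B3)] Let $C'\to C$ be a Galois covering, possibly disconnected, with group $G$ of order prime to $p$, over which $J$ becomes semistable. Let $\hat E$ be the formal group of the semistable model. Then for nilpotent algebras $\mc N$,
\[ \fBr(J)(\mc N)=H^1\bigl(C',\hat E(\O_{C'}\otimes\mc N)\bigr)^G. \]
Indeed, by the Leray spectral sequence the left side is the $H^1$ of the formal group of the N\'eron model over $C$. This formal group maps isomorphically to the $G$-invariants of the direct image of $\hat E$, as one checks on Lie algebras.
\end{enumerate}

\section{Deformations of multiple fibres}

Let $mF$ be a fibre of multiplicity $m>1$. Put $\mc I=\O_X(-F)$ and $F_l=lF$. Let $\nu_l$ be the order of $\mc I|_{F_l}$ in $\Pic(F_l)$, with $\nu_0=1$. We call $l\ge1$ a \emph{jump} if the dualizing sheaf $\omega_{F_l}$ is trivial. We recall the following results of Raynaud (\cite[\S2]{BT}, \cite[\S2.1]{To}).

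\begin{enumerate}
\item[(R1)] Let $M$ be a line bundle on $F_l$ of degree zero on every component. Then $h^0(F_l,M)=h^1(F_l,M)$. The difference $h^1(F_l,M)-h^1(F_{l-1},M)$ is $1$ if $M\simeq\omega_{F_l}$, and $0$ otherwise.
\item[(R2)] The first jump is $1$, and the jump following $l$ is $l+\nu_l$. The sequence $\nu_l$ is non-decreasing, changes only at jumps, and is eventually equal to $m$.
\end{enumerate}

\begin{defn}
The \emph{core} of the fibre is $Z=F_l$, where $l$ is minimal with $\nu_l=m$. Its \emph{conductor} is $h^1(Z,\O_Z)$. We write $r_x$ for the conductor of the fibre over $x\in C$, with $r_x=0$ if the fibre is not multiple, and $r(X)=\sum_x r_x$.
\end{defn}

A tame fibre has core $F$ and conductor one. For a quotient $(E\times C')/(\Z/p\Z)$, the cores are the images of $E$ times the fixed scheme in $C'$.

\begin{prop}\label{core}
Let $\mc X$ be a formal deformation of a neighbourhood of $F$ in $X$ over a complete Noetherian local $W$-algebra with residue field $k$. We do not assume that the fibration extends. Then the core $Z$ lifts to a relative Cartier divisor $\mc Z\subset\mc X$ such that $H^0(\O_{\mc Z})\to H^0(\O_Z)$ is surjective.
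\end{prop}

We call such a lifting \emph{good}. For a good lifting, $H^0(\O_{\mc Z})$ is free and commutes with base change.

\begin{proof}
We work on the formal completion along $F$. Let $l_1<l_2<\dots$ be the indices with $\nu_l>\nu_{l-1}$, and put $l_0=0$. The last of them gives the core. By induction on $i$ we define auxiliary data on deformations over Artinian rings. They will exist on $X$, will determine a good lifting of $F_{l_i}$, and will extend to every lifting of the deformation along a small extension. This proves the proposition.

Write $l=l_{i-1}$ and $l'=l_i$. If $l'=1$, the normal bundle of $F$ has no cohomology. So $F$ lifts uniquely, and the lifting is good because $H^0(\O_F)=k$. Now let $l'\ge2$ and $\nu=\nu_l$. By (R2) we have $l'=l+e\nu$ for some $e\ge1$, and the jumps in $(l,l']$ are $l+\nu,\dots,l+e\nu$. The sheaf $\mc I^\nu$ is trivial on $F_{l'-1}$ but not on $F_{l'}$. So on an affine covering it has generators $u_\alpha$ such that
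\[ \xi_{\alpha\beta}=(u_\alpha-u_\beta)/u_\beta \]
lies in $\mc I^{l'-1}$ and generates the one-dimensional space $H^1(\mc I^{l'-1}/\mc I^{l'})$.

Let $\mc X$ be a deformation over $A$, with the good lifting $\mc Z$ of $F_l$ given by the previous data. The new data consist of a monic polynomial $\Psi\in A[T]$ lifting $T^e$, and of liftings $\tilde u_\alpha$ of $u_\alpha$, such that
\[ \tilde u_\alpha-\tilde u_\beta\in\Psi(\tilde u_\beta)\,\mc I_{\mc Z}. \]
The ideals $\Psi(\tilde u_\alpha)\mc I_{\mc Z}$ then glue to a lifting $\mc V$ of $F_{l'}$, and the $\tilde u_\alpha$ glue to a function $\tilde u$ on $\mc V$. The functions $1,\tilde u,\dots,\tilde u^{e-1}$ and $\Psi(\tilde u)H^0(\O_{\mc Z})$ on $\mc V$ reduce to a space of dimension $e+h^0(\O_{F_l})$. By (R1) this is all of $H^0(\O_{F_{l'}})$, so $\mc V$ is good.

It remains to extend the data to a lifting $\mc X'$ over $A'$, where $A'\to A$ has kernel $\epsilon k$. By induction we have $\mc Z'$. Lift $\Psi$ and the $\tilde u_\alpha$ arbitrarily, keeping the notation, and write
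\[ \tilde u_\alpha-\tilde u_\beta=\Psi(\tilde u_\beta)g_{\alpha\beta}+\epsilon\,o_{\alpha\beta},\qquad g_{\alpha\beta}\in\mc I_{\mc Z'} .\]
Then $o_{\alpha\beta}$ is a well defined function on $F_{l'}$, and $g_{\alpha\beta}$ reduces to $(u_\alpha-u_\beta)/u_\beta^e$. Taylor expansion of $\Psi$ gives
\[ o_{\alpha\gamma}=o_{\alpha\beta}+(1+e\xi_{\alpha\beta})\,o_{\beta\gamma}. \]
So $o$ is a cocycle with values in the line bundle $M$ on $F_{l'}$ with transition functions $1+e\xi_{\alpha\beta}$. Note that $M$ is trivial on $F_{l'-1}$. Changing the $\tilde u_\alpha$ changes $o$ by an arbitrary coboundary. The restriction of $o$ to $F_l$ is the obstruction to lifting $\tilde u|_{\mc Z}$ to $\mc Z'$, and this vanishes because $\mc Z'$ is good. Thus the class of $o$ lies in the kernel of
\begin{equation}\label{restr}
H^1(F_{l'},M)\to H^1(F_l,M).
\end{equation}

Adding $\epsilon T^{e-c}$ to $\Psi$, where $1\le c\le e$, changes $o$ by the cocycle $-\xi_{\alpha\beta}/u_\beta^{c-1}$. Put $\lambda=l'-(c-1)\nu$. This cocycle has values in $\mc I^{\lambda-1}$. It generates $H^1(\mc I^{\lambda-1}/\mc I^\lambda)$, because multiplication by $u^{c-1}$ carries it to $-\xi$. So it spans the kernel of $H^1(F_\lambda,M)\to H^1(F_{\lambda-1},M)$. For the remaining $\lambda\in(l,l']$ this kernel is zero by (R1), as they are not jumps. Hence our $e$ cocycles span the kernel of \eqref{restr}, and we can achieve $o=0$.
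\end{proof}

\begin{prop}\label{semicont}
In a projective family of elliptic surfaces over a complete discrete valuation ring with residue field $k$, the geometric generic fibre $X_\eta$ and the special fibre $X$ satisfy $r(X_\eta)\le r(X)$.
\end{prop}
\begin{proof}
Let $Z$ be the core of a fibre $mF$ of $X$, and let $r$ be its conductor. We first claim that a line bundle $M$ on $Z$, of degree zero on every component and with $h^1(Z,M)\ge r$, is trivial. If $h^1(F_l,M)$ increases both at $l$ and at $l'>l$, then $\mc I^{l'-l}$ is trivial on $F_l$ by (R1), so $l'\ge l+\nu_l$. Hence the $i$-th increase occurs no earlier than the $i$-th jump. The core corresponds to the $r$-th jump. So an increase occurs at the last step, and $M\simeq\omega_Z\simeq\O_Z$.

After a finite extension, every multiple fibre $m'F'$ of $X_\eta$ is defined over the base. It specializes to a multiple fibre $mF$, and $F'$ specializes to $(m/m')F$. Let $\mc Z$ be a good lifting of the core of $mF$, so that $h^1(\O_{\mc Z_\eta})=r$. If $\O(aF')$ is trivial on $\mc Z_\eta$, then by semicontinuity and the claim $\O(a(m/m')F)$ is trivial on $Z$. So $m'$ divides $a$.

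The divisor $\mc Z_\eta$ is vertical with square zero, hence a sum of rational multiples of fibres. It therefore contains the cores of all multiple fibres which specialize to $mF$. Their conductors add up to at most $h^1(\O_{\mc Z_\eta})=r$.
\end{proof}

The conductor also controls the number of moduli of torsors. Let $\mc M$ be the stack of pairs $(f,H)$ consisting of an elliptic surface and an ample line bundle. It is algebraic and locally of finite type over $W$, with affine stabilizers.

\begin{prop}\label{fibre}
Let $\mc Y\subset\mc M_k$ be a smooth irreducible locally closed substack of finite type, on which $r(X)\le r$. Map it to the stack of Weierstra\ss{} data by Lemma \ref{weier}. Then the fibre over $J$ has dimension at most $d(J)+r+g-1$.
\end{prop}
\begin{proof}
By spreading out and (B1) we may assume that everything is defined over a finite field. By the Lang--Weil estimates it suffices to show that the fibre has $O(q^{d(J)+r+g-1})$ points over $\F_q$, each weighted by the inverse of its number of automorphisms. Put $K=\F_q(C)$, and let $n$ be the degree of $H$ on a fibre. The surface $X$ is determined by a class in $H^1(K,J)[n]$.

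We first count the possible local classes at a place $x$ with residue field of order $q_x$. If $r_x=0$ the class is unramified. Then it is trivial if $J$ has good reduction, and has boundedly many values otherwise.

Let $r_x>0$, and let $J^{[r_x]}\subset J(K_x)$ be the kernel of reduction modulo $\mathfrak m_x^{r_x}$. Over the completed maximal unramified extension, the map from $\Pic^0(X)$ to the points of $J$ has kernel generated by $\mc I$. By the main theorem of \cite{BT} it sends the kernel of $\Pic^0(X)\to\Pic(Z)$ onto $J^{[r_x]}$. Since $\mc I|_Z$ has order $m$, this surjection is bijective. So a rational point of $J^{[r_x]}$ is represented by a Frobenius invariant line bundle. By Lang's theorem, applied on every $F_l$, this line bundle descends to $X_{K_x}$.

Tate's pairing identifies $H^1(K_x,J)$ with the dual of $J(K_x)$ \cite[III.7.8]{Mi}. The character given by $X$ is the obstruction to representing a point by a line bundle on $X_{K_x}$ \cite{Li}. Hence the local class is a character of $J(K_x)/(J^{[r_x]}+nJ(K_x))$. This group has order $O(q_x^{r_x-1})$, except at the boundedly many additive places, where it has order $O(q_x^{r_x})$.

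There are $O(q^b)$ reduced divisors of degree $b$ on $C$. So there are $O(q^r)$ possibilities for the multiple fibres together with all local classes. By (B2) there are $O(q^{d(J)+r})$ possibilities for $X$.

Finally we count $H$. Up to translations, its restriction to $X_K$ has at most $|J(K)/nJ(K)|=O(1)$ values. The degrees of $H$ on fibre components are bounded and $H^2$ is fixed, so each restriction leaves boundedly many cosets of $f^*\Pic^0(C)(\F_q)$. This gives $O(q^g)$ choices, each with at least $q-1$ automorphisms.
\end{proof}

\section{Deformations of elliptic fibrations}

As in \cite{Pa}, we write $\Fib_{X/C}$ for the problem of deforming $X$, $C$ and $f$ together.

\begin{thm}\label{lower}
We have $\dim\Fib_{X/C}\ge 1+11\chi+3g-3+r(X)$.
\end{thm}
\begin{proof}
Define a complex $\mc K$ on $C$ by the distinguished triangle
\[ \mc K\to Rf_*\Theta_X\oplus\Theta_C\to Rf_*f^*\Theta_C\to{} .\]
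The groups $T^i=H^i(C,\mc K)$ for $i=0,1,2$ contain the infinitesimal automorphisms, the first order deformations and the obstructions. The top cohomology sheaf $\mc H^2$ of $\mc K$ is the cokernel of $R^1f_*\Theta_X\to R^1f_*f^*\Theta_C$. It is a torsion sheaf, so $T^3=0$ and $T^2$ surjects onto $\bigoplus_x\mc H^2_x$. Put $t^i=\dim T^i$. Since $K_X^2=0$, Riemann--Roch gives
\[ t^1-t^2-t^0=-\chi(\Theta_X)-\chi(\Theta_C)+\chi(f^*\Theta_C)=10\chi+(3g-3)+\chi .\]

Let $Z$ be the core of the fibre over $x$, and let $U$ be an affine neighbourhood of $x$. Consider a deformation $\mc X\to\mc C$ over $A$ and a small extension $A'\to A$. As $H^2(f^{-1}U,\Theta_X)=0$, the surface $\mc X|_U$ has a lifting $\mc X'$. The obstruction to extending $f$ to $\mc X'$ is a class $o\in H^1(f^{-1}U,f^*\Theta_C)$. It represents the image in $\mc H^2_x$ of the global obstruction.

Choose a good lifting $\mc Z'\subset\mc X'$ of $Z$, with reduction $\mc Z$ over $A$. The map from $\mc Z$ to $\mc C|_U$ factors over $\Spec H^0(\O_{\mc Z})$. It extends to $\mc Z'$, because $H^0(\O_{\mc Z'})\to H^0(\O_{\mc Z})$ is surjective and $U$ is smooth. So $o$ is killed by the surjection
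\[ H^1(f^{-1}U,f^*\Theta_C)\to H^1(Z,f^*\Theta_C)\simeq k^{r_x}. \]
Taking $A'=k[\epsilon]$, we see that this surjection factors over $\mc H^2_x$. Thus all obstructions lie in a subspace of codimension $r(X)$ in $T^2$. The hull is therefore a quotient of a power series ring over $W$ in $t^1$ variables by at most $t^2-r(X)$ relations.
\end{proof}

If $X$ is not isotrivial, this bound equals $\tau+g+\chi+r(X)$. For isotrivial surfaces of large base genus it is too weak, and we use a different deformation problem.

\subsection{Isotrivial deformations}
Let $X$ be isotrivial. If $\delta=2$, fix liftings of $\alpha,\beta$ to $W$, and hence a lifting $\tilde\jmath$ of $j$. Let $\Iso_{X/C}\subset\Fib_{X/C}$ be the closed subproblem defined by requiring, over the smooth locus of $f$, that $a_4=0$ if $\delta=6$, that $a_6=0$ if $\delta=4$, and that $j=\tilde\jmath$ if $\delta=2$.

\begin{thm}\label{loweriso}
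If $X$ is isotrivial, then $\dim\Iso_{X/C}\ge\tau+g+\chi+r(X)$.
\end{thm}
\begin{proof}
Let $\Sigma\subset C$ be a non-empty finite set outside of which $f$ is smooth. Over $C\setminus\Sigma$, or over a punctured formal disc, an isotrivial deformation is a torsor under the twist of a fixed elliptic curve by a $\mu_\delta$-torsor. Such deformations, and isomorphisms between them, always lift.

Formal patching, as in \cite[\S3]{BeM}, therefore shows that $\Iso_{X/C}$ is formally smooth over the product of the isotrivial deformation problems of the germs $X\times_C\Spec\hat\O_{C,x}$, $x\in\Sigma$. The relative tangent space is $H^1(C,\mc A)$, where $\mc A=f_*\Theta_X$ is the sheaf of infinitesimal automorphisms. In particular the local problems have finite dimensional tangent spaces, and so have hulls $R_x$.

Outside $\Sigma$ the sheaf $\mc A$ is an extension of $\Theta_C$ by $L^{-1}$. So we have $\chi(\mc A)=\chi(\Theta_C)+\chi(L^{-1})-\sum c_x$, with integers $c_x$ which depend only on the germs. We obtain
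\begin{equation}\label{patch}
\dim\Iso_{X/C}=\dim\widehat{\bigotimes}_{x\in\Sigma}R_x+4g-4+\chi+\sum_{x\in\Sigma} c_x ,
\end{equation}
the tensor product being over $W$. It has dimension at least $1+\sum(\dim R_x-1)$. Let $\mu_x$ be the order of $h$ at $x$. Since $\sum\mu_x=\delta\chi$, it suffices to prove
\begin{equation}\label{local}
\dim R_x\ge1+\mu_x+r_x-c_x .
\end{equation}

This is a statement about one germ, so we may use another surface. Put $\mu=\mu_x$. Let $J_0\to\P^1$ be the rational Jacobian surface with the same $j$-invariant, with $L=\O(1)$, and with $h=t^\mu$ if $\mu>0$ and $h=t-1$ if $\mu=0$. Its germ at $0$ is that of $J$ at $x$. As $J_0$ is rational, local torsor classes can be prescribed freely \cite[\S5.4]{CD}. So there is a torsor which has our germ at $0$ and no multiple fibre elsewhere. Pull it back along the covering $s^\delta=1-t$ and take the minimal model $X_1\to\P^1$. This surface has $\chi=\mu$. It contains $\delta$ copies of our germ, and all its other fibres are smooth.

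Let $B$ be the normalization of a component of maximal dimension of the hull of $\Fib_{X_1/\P^1}$. By Lemma \ref{weier}, $a_4$ and $a_6$ are binary forms over $B$ of degrees $4\mu$ and $6\mu$. The pairs of the shape $(0,h)$, $(h,0)$ or $(\alpha h^2,\beta h^3)$, according to $\delta$, form a smooth subscheme of codimension $(10-\delta)\mu+1$ near our point. So this many equations in $B$ make the family isotrivial, and Theorem \ref{lower} gives
\[ \dim\Iso_{X_1/\P^1}\ge(\delta+1)\mu-3+\delta r_x .\]
Now \eqref{patch} for $X_1$ yields
\[ \delta\dim R_x\ \ge\ \dim R_x^{\hat\otimes\delta}\ \ge\ 1+\delta(\mu+r_x-c_x). \]
As $\dim R_x$ is an integer, \eqref{local} follows.
\end{proof}

\begin{cor}\label{polarized}
Let $\mc D$ be $\Iso_{X/C}$ if $X$ is isotrivial, and $\Fib_{X/C}$ otherwise. Let $\mc D_H$ be the problem of deforming in addition a line bundle $H$. Then
\[ \dim\mc D_H\ge\tau+g+r(X). \]
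\end{cor}
\begin{proof}
The liftings of $H$ to the versal family of $\mc D$ are described by $h^1(\O_X)$ further variables and at most $h^2(\O_X)$ further relations. Moreover $H$ has a one-dimensional group of automorphisms. So $\dim\mc D_H\ge\dim\mc D-\chi$.
\end{proof}

\section{Brauer groups of Jacobian elliptic surfaces}

\begin{thm}\label{brauer}
Let $S$ be an irreducible locally closed substack of the stack of minimal Weierstra\ss{} data over $k$, and let $d$ be the generic value of $d(J)$ on $S$. Assume that the generic member is not isotrivial, or that all members are isotrivial with the same $j$-invariant. Then
\[ \dim S+d\le\tau .\]
\end{thm}

We put $s=\dim S$, and we shrink $S$ freely so that all discrete invariants are constant. Let $a$ be the number of additive fibres.

\subsection{The isotrivial case}

\begin{proof}[Proof of Theorem \ref{brauer} for isotrivial families]
Extracting the $\delta$-th root of $h$ gives a $\mu_\delta$-covering $C'\to C$ with $a$ branch points, over which $J$ becomes a constant curve $E$. Coverings of this type form a smooth stack $\mc B\supset S$ of dimension $3g-3+a$, with tangent spaces $H^1(\Theta_{C'})^{\mu_\delta}$.

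By (B3) we have $\fBr(J)=H^1(C',\hat E)^{\mu_\delta}$. Its Lie algebra $V=H^1(C,L^{-1})$ is an eigenspace in $H^1(\O_{C'})$. By Riemann--Roch, the eigenspace $\bar V$ for the inverse character satisfies $\dim V-\dim\bar V=2\chi-a$. As $p\equiv\pm1$ modulo $\delta$, every power of the Frobenius $\varphi$ maps $V$ to $V$ or to $\bar V$.

If $E$ is ordinary, $\fBr(J)$ is a direct factor of the formal Picard group of $C'$, and $d=0$. If $E$ is supersingular, multiplication by $p^i$ on $\hat E$ is the $2i$-th power of Frobenius, up to an isomorphism. On $\fBr(J)$ it therefore factors as a power of the Frobenius of this formal group, followed by a homomorphism whose derivative is the linearization of $\varphi^{2i}|_V$. In both cases $d$ is at most the dimension of the $\varphi$-nilpotent part of $V$. So it suffices to bound by $\tau$ the dimension of the stack of pairs $(C',\xi)$, with $\xi\in V$ nilpotent.

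The locus $\xi=0$ has dimension $3g-3+a$. Consider a point with $\varphi^i\xi=0$ and $\zeta=\varphi^{i-1}\xi\ne0$. Write $\zeta_{\alpha\beta}^p=g_\alpha-g_\beta$. Then $\eta=dg_\alpha$ is a non-zero regular differential on $C'$, and an eigenvector for $\mu_\delta$. On the first order deformation of $C'$ with class $v$, the $p$-th power of any lifting of $\zeta$ is $\pm\epsilon\,(v\cup\eta)$. The cup product with $\eta$ maps $H^1(\Theta_{C'})$ onto $H^1(\O_{C'})$, since $\eta\colon\Theta_{C'}\to\O_{C'}$ has torsion cokernel. So the equations $\varphi^i\xi=0$, with values in $V$ or in $\bar V$, are independent at our point. The dimension is thus at most
\[ 3g-3+a+\max(0,2\chi-a)\le3g-3+\delta\chi. \qedhere\]
\end{proof}

\subsection{A degeneration}
From now on $j$ is not constant. Then $\chi>0$ and $p_g=g-1+\chi$. Automorphism groups are finite, so we may replace $S$ by a variety of dimension $s$ which is generically finite over it. Put
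\[ N=\deg j,\qquad A=12\chi-N. \]
Every additive fibre contributes at least $2$ to $A$, and the other fibres contribute nothing. So $A\ge2a$. Note that $j$ and the set of additive fibres determine $J$ up to finitely many quadratic twists.

\begin{lemma}\label{units}
Consider smooth $n$-pointed curves $(Y,\Sigma)$ of genus $\gamma$ together with a non-constant function $u$ which is invertible outside $\Sigma$. A family of such triples has at most $2\gamma-2+n$ moduli.
\end{lemma}
\begin{proof}
Extracting $p$-th roots, we may assume $du\ne0$. First order deformations with fixed orders along $\Sigma$ are given by the $H^1$ of the complex $\Theta_Y(-\Sigma)\to\O_Y$, $v\mapsto v(u)/u$. This map is injective, with cokernel of length $2\gamma-2+n$.
\end{proof}

\begin{prop}\label{degeneration}
We have $2d\le 2p_g+N-s$.
\end{prop}
\begin{proof}
We may assume $s\ge1$. Fix an ordinary $j$-invariant $j_0\in k\setminus\{0,1728\}$. Let $\Sigma\subset C$ consist of the points over $0,1728,\infty,j_0$ and the points with singular fibre. Choose $x_1\in\Sigma$ over $j_0$, with ramification index $e$. After a generically finite base change the points of $\Sigma$ are sections, and the family $(C,\Sigma)$ extends to a family of stable pointed curves over a normal projective variety $\bar S$. The pointed curve determines $J$ up to finitely many choices, so $\bar S$ is generically finite over its image in the moduli space.

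\emph{Step 1: the choice of a boundary divisor.} Let $\psi$ be the cotangent line bundle at $x_1$. By \cite[Theorem 0.4]{Ke} it is nef, and it is big on every subvariety of the moduli space which meets the locus of smooth curves. So $\psi^s>0$ on $\bar S$. The leading coefficient of $j-j_0$ at $x_1$ is a rational section $\sigma$ of $\psi^e$. Intersecting its divisor with $\psi^{s-1}$, we find a prime divisor $D\subset\bar S$ with
\[ \operatorname{ord}_D\sigma\ne0\quad\text{and}\quad\psi^{s-1}\cdot D>0 .\]
Let $R$ be a sufficiently large finite extension of the valuation ring of $D$. Let $\mc C$ be the stable pointed curve over $R$, and let $Y_1$ be the component of its special fibre which contains $x_1$.

The map $j$ extends to $\mc C$. Indeed, $\mc C$ arises from the stable map limit by contracting trees, each having at most two marked or attaching points. Suppose that $j$ is not constant on such a tree. Then for each $c\in\{0,1728,\infty\}$ the tree meets a connected component of $j^{-1}(c)$ in the special fibre. Each of these three components contains a marked point, because the Stein factorization of $j$ is finite and flat over $\P^1_R$. This gives three marked or attaching points on the tree, a contradiction.

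If $j$ were not constant on $Y_1$, then $\sigma$ would be a unit at $D$. So $j$ contracts $Y_1$ to $j_0$. Let the normalization of $Y_1$ have genus $\gamma$ and $n$ special points. The bundle $\psi|_D$ depends only on this pointed curve. As $\psi^{s-1}\cdot D>0$, the pointed curve has $s-1$ moduli. Dividing $j-j_0$ by a power of a uniformizer of $R$, we get a function on $Y_1$ which vanishes at $x_1$ and is invertible outside the special points. Its scalar multiples add one parameter, so Lemma \ref{units} gives
\begin{equation}\label{bubble}
s\le2\gamma-2+n .
\end{equation}

\emph{Step 2: the limit of the formal Brauer group.} Level three structures on $J$ give a covering $C'\to C$ with group $G=\mathrm{SL}_2(\Z/3\Z)$, branched only in $\Sigma$. As $p$ does not divide $|G|=24$, it extends to an admissible covering $\mc C'\to\mc C$, and $\mc C'$ maps to the modular curve $X(3)$. Let $\hat E$ be the pullback of the formal group of the universal curve, and let $\lambda^{-1}$ be its Lie algebra. The bundle $\lambda$ has positive degree on the components where $j$ is not constant, and degree zero on the others. So $\lambda^{-1}$ has no sections on the special fibre $\mc C'_0$. Hence
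\[ \Phi(\mc N)=H^1\bigl(\mc C',\hat E(\O_{\mc C'}\otimes_R\mc N)\bigr)^G \]
is an exact functor on nilpotent $R$-algebras with free tangent space, and so a formal Lie group over $R$. By (B3) its generic fibre is $\fBr(J)$. The dimension of the kernel of $p^i$ does not drop under specialization. So it suffices to show that the special fibre $\Phi_0$ contains a $p$-divisible formal group of dimension at least $(s-N)/2$.

Let $Y\supset Y_1$ be the union of the components of $\mc C_0$ which are contracted to $j_0$. Let $\partial$ be the set of points where $Y$ meets the other components, and let $Y',\partial'$ be the preimages in $\mc C_0'$. The ideal $\O_{Y'}(-\partial')$ of $\O_{\mc C'_0}$ gives a homomorphism
\[ P=H^1\bigl(Y',\hat E(\O_{Y'}(-\partial')\otimes-)\bigr)^G\longrightarrow\Phi_0 .\]
It is injective on Lie algebras. Indeed, every connected component of the closure of $\mc C_0'\setminus Y'$ contains a curve on which $j$ is not constant, so $\lambda^{-1}$ has no sections there.

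The points of $X(3)$ over $j_0$ form one orbit with stabilizer $\{\pm1\}$. So $Y'$ is induced from an admissible double covering $Y''\to Y$. Since $j_0$ is ordinary, $\hat E\simeq\hat\G_m$ on $Y''$. Thus $P$ is the anti-invariant part of the formal Picard group of $Y''$, rigidified along the preimage $\partial''$ of $\partial$. This Picard group is a semiabelian variety, so $P$ is $p$-divisible.

Let $\Sigma_Y$ and $\Sigma''$ be the sets of marked points on $Y$ and $Y''$, and put $\Lambda=\deg\omega_Y(\partial+\Sigma_Y)$. By stability and \eqref{bubble} we have $\Lambda\ge s$. The sheaf $\omega_{Y''}(\partial''+\Sigma'')$ has degree $2\Lambda$. Riemann--Roch now gives
\begin{align*}
2\dim P&=2h^1(\O_{Y''}(-\partial''))-2h^1(\O_Y(-\partial))\\
&=\Lambda+(|\partial''|-|\partial|)-(|\Sigma''|-|\Sigma_Y|).
\end{align*}
A point of $\Sigma_Y$ either comes from a fibre of type $\mathrm I_0^*$, and then it is a branch point, or it is one of the at most $N$ marked points with $j=j_0$. So $2\dim P\ge s-N$.
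\end{proof}

\subsection{An isotropy argument}
Proposition \ref{degeneration} is not sufficient if $s$ is close to $\tau$. We will show that in this range $d=0$.

\begin{lemma}\label{isotropic}
Let $K$ be a finitely generated extension of $k$. Let $J$ be a Jacobian elliptic surface, smooth over $K$, with non-constant separable $j$-map and $d(J)>0$. Then there is a non-zero $\omega\in H^0(\Omega^2_{J/K})$ such that the classes
\[ \mathrm{KS}(v)\cup\omega\in H^1(\Omega^1_{J/K}),\qquad v\in\mathrm{Der}_k(K), \]
form a totally isotropic subspace for the cup product. Here $\mathrm{KS}$ is the Kodaira--Spencer map.
\end{lemma}
\begin{proof}
As $dj\ne0$, a global $1$-form on $J$ vanishes on the general fibre, and so comes from $C$. Also $H^1(\O_J)=H^1(\O_C)$. Together with duality, this shows that the Hodge spectral sequence degenerates. Hence so does the conjugate one.

Thus $H^2_{\mathrm{dR}}(J/K)$ has a Hodge filtration $\Fil^2\subset\Fil^1$ and a conjugate filtration $\Con_0\subset\Con_1=\Con_0^\perp$. The Cartier isomorphism identifies $\Con_1/\Con_0$ with the Frobenius pullback $\varphi_K^*H^1(\Omega^1)$, compatibly with the pairings. The conjugate filtration is horizontal for the Gauss--Manin connection, and the induced connection on $\varphi_K^*H^1(\Omega^1)$ is the canonical one \cite{Ka}.

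For a subspace $U$, let $\bar U$ be the image of $U\cap\Fil^1$ in $H^1(\Omega^1)$. Put $U_1=\Con_0$, and let $U_{i+1}$ be the preimage of $\varphi_K^*\bar U_i$ in $\Con_1$. By induction the $U_i$ are increasing, horizontal and totally isotropic. Let $U$ be their union. If $\omega\in U\cap\Fil^2$, then $\nabla_v\omega\in U\cap\Fil^1$, so $\mathrm{KS}(v)\cup\omega$ lies in the totally isotropic space $\bar U$. It remains to see that $U\cap\Fil^2\ne0$, and for this we may pass to $\bar K$.

The group $H^2(J,\mu_p)=H^1(\Omega^1_{\log})$ embeds into the algebraic group
\[ \{w\in\Fil^1\cap\Con_1 : w\equiv\varphi_K^*\bar w \bmod\Con_0\}. \]
It is infinite by (B2). So this algebraic group contains the image of an additive polynomial $w(t)=\sum_{i=1}^nw_it^{p^{i-1}}$ with $w_n\ne0$. Comparing coefficients gives
\[ w_1\in\Con_0,\qquad w_{i+1}\equiv\varphi_K^*\bar w_i,\qquad\bar w_n=0 .\]
Hence $w_i\in U_i$ for all $i$, and $w_n\in U\cap\Fil^2$.
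\end{proof}

\begin{prop}\label{small}
We always have $s\le\tau$. If $d>0$, then $s\le2g-2+6\chi+A$.
\end{prop}
\begin{proof}
Let $\ell$ be the number of points of $C$ with $j\in\{0,1728\}$. Let $a'$ of them have additive fibres, and put $a''=a-a'$. At a point which is not additive, the ramification index of $j$ is divisible by $3$ over $0$, and by $2$ over $1728$. So $\ell\le5N/6+a'$. Lemma \ref{units}, applied to $j/(j-1728)$, gives
\[ s\le2g-2+\ell+a''\le2g-2+5N/6+a\le\tau .\]
If $j$ is inseparable, then $\ell\le2N/p\le6\chi$, and the second claim follows as well. So assume that $j$ is separable and $d>0$.

\emph{Step 1: the tangent space.} Let $\Sigma$ consist of the ramification points of $j$, the points over $0$ and $1728$, and the points with singular fibre. The triples $(C,\Sigma,j)$, with $\Sigma$ ordered, form a Deligne--Mumford stack. We replace $S$ by an \'etale chart of the corresponding reduced locus in this stack, over which $J$ is defined. Put $K=k(S)$. The singular fibres lie over rational points, so $J$ is smooth over $K$. The $s$-dimensional space $T=\mathrm{Der}_k(K)$ embeds into the tangent space
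\[ H^0\bigl(j^*\Theta_{\P^1}/\Theta_C(-\Sigma)\bigr)=\bigoplus_{y\in\Sigma}K[t]/(t^{\rho_y+1}). \]
Here $t$ is a coordinate at $y$, and $\rho_y$ is the different exponent of $j$. Write $\rho_y=e_y-1+\sigma_y$, with $e_y$ the ramification index.

The numbers $e_y$ and $\rho_y$ are constant on $S$. So the $y$-component of a vector in $T$ is a combination of $1$ and of the $t^i$ with $p\mid i$ and $e_y\le i\le\rho_y$. The constant term vanishes if $j(y)\in\{0,1728,\infty\}$. Hence the dimension $n_y$ of the $y$-component of $T$ is at most $\lceil\sigma_y/p\rceil$ over these three values, and at most $1+\lceil\sigma_y/p\rceil$ elsewhere.

Call $y$ \emph{simple} if its fibre is smooth, $j(y)\ne0,1728$ and $\rho_y=1$. Let $b$ be the number of simple points. For the other points we use $p\ge5$ to get the following bounds.
\begin{itemize}
\item If $j(y)\ne0,1728$, then $n_y\le\rho_y/2$, unless the fibre is additive, in which case $n_y\le\rho_y/2+1$.
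\item If $j(y)\in\{0,1728\}$, then $n_y=0$ if $\sigma_y=0$, and $n_y\le(\sigma_y+1)/2$ otherwise.
\end{itemize}
Let $w$ be the number of points over $0$ and $1728$ with $\sigma_y>0$. At these points $p$ divides $e_y$, so the earlier estimate improves to $\ell+w\le5N/6+2a'$. The Hurwitz formula reads
\[ \sum_{j(y)\ne0,1728}\rho_y+\sum_{j(y)\in\{0,1728\}}\sigma_y=2g-2+\ell .\]
Let $T_1\subset T$ be the subspace of vectors supported at simple points. Summing up, we obtain
\begin{equation}\label{nonsimple}
2(s-\dim T_1)\le2g-2+5N/6+2a-b\le2g-2+10\chi+A/6-b .
\end{equation}

\emph{Step 2: the Kodaira--Spencer map on $T_1$.} At a simple point write $j=c_y+t^2$, after a separable extension of $K$. A vector $v\in T_1$ is determined by the values $v(c_y)$. Let $\mc E\to X(3)$ be the universal curve over $k$. Extend $v$ to a derivation $\tilde v$ of $K(J)$ by requiring that, over the level three covering of $C$, it kills $k(\mc E)$.

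On $C$, the derivation $\tilde v$ is regular outside the simple points, and it preserves the other points of $\Sigma$. Now $J$ arises from the pullback of $\mc E$ by toroidal blow-ups, a tame quotient and contractions. Away from the simple points $\tilde v$ is logarithmic along the fibres over $\Sigma$ and along the torsion sections, so it survives each of these steps. Thus $\tilde v$ is regular on $J$ outside the fibres $J_y$ over simple points, and $\mathrm{KS}(v)$ is represented by its principal parts.

Near $J_y$ we have local coordinates $t,z$, with $z$ coming from $\mc E$. The principal part is $\pm v(c_y)\partial_t/2t$. Write $\omega=\omega(y)\,dt\wedge\theta$ along $J_y$, where $\theta$ is an invariant differential. Then
\[ \mathrm{KS}(v)\cup\omega=\pm\tfrac12\sum_{y\text{ simple}}v(c_y)\,\omega(y)\,\varepsilon_y. \]
Here $\varepsilon_y\in H^1(\Omega^1)$ is the class of the principal part $\theta_\alpha/t$ along $J_y$, the $\theta_\alpha$ being local liftings of $\theta$ to $1$-forms on $\mc E$.

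The $\varepsilon_y$ are pairwise orthogonal, as they have disjoint supports. We have $\theta_\alpha-\theta_\beta=\kappa_{\alpha\beta}\,dj=2t\kappa_{\alpha\beta}\,dt$, where $\kappa\in H^1(\O_{J_y})$ is the Kodaira--Spencer class of $\mc E$ applied to $\theta$. This class is non-zero. So near $J_y$ the class $\varepsilon_y$ is given by the cocycle $2\kappa\,dt$. Taking the residue of its product with $\theta/t$, we get $\varepsilon_y^2=\pm2\int_{J_y}\kappa\cup\theta\ne0$.

Now take $\omega$ as in Lemma \ref{isotropic}. It is a non-zero section of $\Omega^1_C\otimes L$, so it vanishes at no more than $2g-2+\chi$ simple points. The quadratic form $\sum_y v(c_y)^2\omega(y)^2\varepsilon_y^2$ in $b$ variables therefore has corank at most $2g-2+\chi$, and it vanishes on $T_1$. So
\[ 2\dim T_1\le b+2g-2+\chi .\]
Together with \eqref{nonsimple} this gives $s\le2g-2+11\chi/2+A/12$, which implies the claim.
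\end{proof}

\begin{proof}[Proof of Theorem \ref{brauer} for non-isotrivial families]
If $d=0$, the first part of Proposition \ref{small} applies. If $d>0$, its second part and Proposition \ref{degeneration} give
\[ 2(s+d)\le2p_g+N+s\le(2g-2+2\chi)+N+(2g-2+6\chi+A)=2\tau .\qedhere\]
\end{proof}

\section{Liftings of elliptic surfaces}

\begin{thm}\label{main}
Let $f\colon X\to C$ be an elliptic surface over $k$, and let $H$ be an ample line bundle on $X$. Then there is a discrete valuation ring $V$, finite and flat over $W$, and a morphism $\mc X\to\mc C$ of smooth projective $V$-schemes with an ample line bundle on $\mc X$, whose special fibre is $(f,H)$.
\end{thm}
\begin{proof}
Put $r=r(X)$. Let $R$ be the hull of the problem $\mc D_H$ of Corollary \ref{polarized}, and let $t^0$ be the dimension of its space of infinitesimal automorphisms. Then
\[ \dim R-t^0\ge\tau+g+r .\]

Let $\mc M'$ be $\mc M_k$ if $X$ is not isotrivial. Otherwise let $\mc M'$ be the closed locus in $\mc M_k$ of isotrivial surfaces with the same $j$-invariant. Then $\dim R/pR-t^0$ is the dimension of $\mc M'$ at $(f,H)$.

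Consider an irreducible component of $\mc M'$ through this point, with its reduced structure. On a smooth dense open part $\mc Y$ the conductor is constant, and it is at most $r$ by Proposition \ref{semicont}. Shrinking $\mc Y$, we may assume that its image $S$ in the stack of Weierstra\ss{} data is locally closed and that $d(J)=d$ is constant. If $X$ is not isotrivial, neither is the generic member of $S$. Proposition \ref{fibre} and Theorem \ref{brauer} give
\[ \dim\mc Y\le\dim S+d+r+g-1\le\tau+g+r-1 .\]

Hence $\dim R/pR<\dim R$, and $p$ is not nilpotent in $R$. A maximal ideal of $R[1/p]$ gives a local homomorphism from $R$ to the ring of integers $V$ of a finite extension of $W[1/p]$. The resulting formal lifting carries a lifting of $H$, so it is algebraizable by Grothendieck's existence theorem.
\end{proof}

\begin{cor}\label{surfaces}
In characteristic $p\ge5$, every smooth projective surface of Kodaira dimension at most one has a projective lifting to characteristic zero. For $p=2$ and $p=3$ this is false, even for elliptic surfaces.
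\end{cor}
\begin{proof}
We may assume that the surface is minimal, since blow-ups of points lift to blow-ups of sections. The plane and ruled surfaces clearly lift. For abelian surfaces and K3 surfaces see \cite{NO} and \cite{De}. As $p\ge5$, all remaining surfaces are elliptic by the classification of Bombieri and Mumford \cite{BoM}, and Theorem \ref{main} applies. The last statement is Partsch's theorem \cite{Pa}.
\end{proof}

\end{document}
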